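\documentclass[fleqn,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\slem}{sl}

\title[Percolation of balls in planar maps]{Exact percolation laws for random balls in large planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove from a large random planar quadrangulation a ball of independent random radius around each vertex, and ask whether what is left percolates. We compute the percolation probability in the infinite quadrangulation for an arbitrary law of the radii, in terms of a second order recursion and its linearization. For balls of fixed radius, the threshold is an explicit algebraic number. In the scaling limit this solves Gilbert's continuum model on the Brownian plane: the complement of a Poisson family of unit balls of intensity $\lambda$ percolates if and only if $\lambda<2.111\ldots$, with a probability given by lemniscatic functions. When the radii have the scale-invariant tail $\mu\,r^{-4}$, the transition takes place at $\mu=49/576$. Below this value, large vacant clusters converge to the stable carpets, with an explicit index that sweeps the whole interval $(3/2,2)$.
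\end{abstract}

\maketitle

\section{Introduction}

In a large random planar map, the complement of a ball has many components. The ball together with all of them but one is called a \emph{hull}, and the statistics of a single hull is well understood \cite{Kr,CLG2}. In \cite{Gu}, Guitter considered an infinitely large map cut in two by the boundary of one hull. He computed the probability that the infinite part of the map lies on either side, together with the laws of the perimeter and of the finite volume.

This paper asks the same question for a \emph{positive density} of balls. The balls now overlap and form barriers, and deciding on which side the infinite part of the map lies is a percolation problem. It is the Boolean model, introduced by Gilbert \cite{Gi} in the Euclidean plane. There the transition is known to be sharp \cite{ATT}, but its location is known only numerically. On random maps, exact thresholds have been found for \emph{Bernoulli} percolation \cite{An,AC,MN,BCM}, and M\'enard \cite{Me} computed the site percolation probability of the infinite triangulation. These computations use the independence of the sites or edges. In the Boolean model the dependence extends over the radius of the balls, and passes through the metric of the map. To our knowledge no threshold was known for it, on maps or on the Brownian plane.

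We show that the model is exactly solvable, whatever the law of the radii. For balls of fixed radius, we deduce the threshold and the percolation probability of the vacant set on the Brownian plane. For scale-invariant radii, we find that the vacant clusters leave the Brownian universality class. They are maps with large faces in the sense of \cite{LGM}, and converge to the stable carpets of \cite{CMR}. These carpets are usually obtained by coupling the map to a critical $O(n)$ model \cite{BBG}; here they are cut out of an undecorated quadrangulation. This is a metric counterpart of the construction of the conformal loop ensembles from Brownian loop soups \cite{SW} (see \cite{NW} for other Euclidean soups).

The proof computes in two ways the generating function of maps whose boundary is avoided by all the balls. The first way is the gasket decomposition of \cite{LGM,BBG}, which was applied to Bernoulli percolation in \cite{BCM,Me}. The second uses labelled trees with label-dependent weights, and a first integral that truncates their recursion, as in \cite{BDG2}. The new point is that, for the Boolean model, both apply to the same series, and that comparing them gives the percolation probability.

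Section~\ref{sec:summary} states the results. Section~\ref{sec:strategy} sets up the two computations (Sect.~\ref{sec:gf}) and the limit of infinite maps (Sect.~\ref{sec:infinite}). Section~\ref{sec:explicit} derives the percolation probability (Sect.~\ref{sec:theta}) and treats balls of fixed radius, on maps (Sect.~\ref{sec:fixed}) and on the Brownian plane (Sect.~\ref{sec:plane}). Section~\ref{sec:soup} deals with scale-invariant radii, and Section~\ref{sec:conclusion} lists what remains open.

\section{Summary of the results}\label{sec:summary}

Quadrangulations are planar and rooted at an oriented edge. We colour their vertices properly in black and white, so that the root edge starts from a black vertex. Let $\rho$ be a random variable with values in $\{0,2,3,4,\dots\}$, and set
\[
t_j=\PP(\rho\le j)\ ,\qquad t=t_0=t_1>0\ .
\]
Each vertex $v$ receives an independent copy $\rho_v$ of $\rho$. Its \emph{ball} is $\{u:\ d(u,v)<\rho_v\}$, where $d$ is the graph distance; it is empty if $\rho_v=0$. An edge is \emph{covered} if its black endpoint lies in some ball, and \emph{vacant} otherwise. (Looking at the black endpoint and excluding $\rho=1$ are rounding conventions that simplify the formulas.) The connected components of the graph formed by the vacant edges are the \emph{vacant clusters}.

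The uniform infinite planar quadrangulation (UIPQ) is the local limit of uniform quadrangulations with $N\to\infty$ faces. It is locally finite and one-ended \cite{Kr}. Let $\theta$ be the probability that its root edge belongs to an infinite vacant cluster. If the root edge belongs to a finite cluster, one face of this cluster contains the infinite part of the map. We call $2J$ the degree of this face, which is the hull perimeter of the cluster. We set $J=\infty$ if the cluster is infinite, and leave $J$ undefined if the root edge is covered.

\subsection{The percolation probability}

Assume first that $\rho\le K$ for some $K\ge2$. Set $S_j=2$ and $\phi_j=1$ for $j\ge K-1$, and continue both sequences down to the index $-1$ by
\begin{equation}\label{eq:rec}
S_{j-1}+S_j+S_{j+1}=12\Big(1-\frac{t_j}{S_j}\Big)\ ,\qquad
\phi_{j-1}+\phi_j+\phi_{j+1}=\frac{12\,t_j}{S_j^2}\,\phi_j\qquad(j\ge0)\ .
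\end{equation}
The second recursion is the linearization of the first. Define
\begin{equation}\label{eq:kappachi}
\kappa=12-S_{-1}-S_0=\frac{12\,t}{S_0}+S_1\ ,\qquad
\chi=\phi_{-1}+\phi_0=\frac{12\,t}{S_0^2}\,\phi_0-\phi_1\ ,
\end{equation}
and consider the condition
\begin{equation}\tag{$\star$}\label{eq:star}
S_j>0\ \text{ and }\ \phi_j>0\ \text{ for all } j\ge0\ ,\qquad \chi>0\ .
\end{equation}

\begin{theorem}\label{thm:main}
For bounded radii, $\theta>0$ if and only if \eqref{eq:star} holds, and in that case
\[
\theta=\frac14\sqrt{\chi\,\kappa}\ .
\]
Almost surely, every face of an infinite vacant cluster contains only a finite part of the map.

For unbounded radii, $\theta$ is the decreasing limit as $K\to\infty$ of the percolation probability $\theta_K$ for the radii $\min(\rho,K)$.
\end{theorem}

\subsection{Balls of fixed radius and the Brownian plane}

Fix $r\ge2$, and let $\rho=r$ with probability $p$ and $\rho=0$ otherwise. Then $t_j=1-p$ for $j<r$, and $\chi$ is a rational function of $p$.

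\begin{theorem}\label{thm:fixed}
Let $p_c(r)$ be the smallest positive zero of $\chi$. Then $\theta>0$ if and only if $p<p_c(r)$. At $p=p_c(r)$, we have $\PP(J>\ell)\sim c\,\ell^{-1/6}$ for some $c>0$. For $p>p_c(r)$, there is almost surely an infinite self-avoiding dual path that crosses only covered edges.
\end{theorem}

For $r=2$ we find $S_0=2+6p$, $\phi_0=1-3p$, $\kappa=8/(1+3p)$ and $\chi=2(1-9p)/(1+3p)^2$, so that
\[
p_c(2)=\frac19\ ,\qquad \theta=\sqrt{\frac{1-9p}{(1+3p)^3}}\quad\text{for } p\le\frac19\ .
\]
The next threshold $p_c(3)=0.0233\ldots$ is a root of $2-87p+36p^2+648p^3-810p^4+243p^5$.

Now divide the distances in the UIPQ by $r$, and give mass $8/(9r^4)$ to each vertex. As $r\to\infty$, this space converges to the Brownian plane, in its usual normalization, for the local Gromov--Hausdorff--Prokhorov topology (see \cite{CLG1}, and \cite{We} for the version with measures). On the Brownian plane, take a Poisson point process with intensity $\lambda$ times the volume measure, and remove the open unit balls centred at its points. Let $\Theta(\lambda)$ be the probability that the root lies in an unbounded path-connected component of what is left.

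The answer involves the lemniscatic sine, defined by $\slem''=-2\slem^3$, $\slem(0)=0$, $\slem'(0)=1$. Set
\[
\Phi(\tau)=1-\frac32\,\slem^4(\tau)+\frac32\,\slem(\tau)\,\slem'(\tau)\int_0^\tau\slem^2(x)\,dx\ .
\]
This function equals $-1/2$ at the first maximum of $\slem$. Let $\tau_c=1.089\ldots$ be its first positive zero.

\begin{theorem}\label{thm:plane}
Let $\lambda_c=\frac32\tau_c^4=2.111\ldots$ Then
\[
\Theta(\lambda)=\sqrt{\Phi\big((2\lambda/3)^{1/4}\big)}\quad\text{for }\lambda<\lambda_c\ ,\qquad
\Theta(\lambda)=0\quad\text{for }\lambda\ge\lambda_c\ .
\]
Moreover $r^4p_c(r)\to\frac89\lambda_c$ as $r\to\infty$.
\end{theorem}

As a check, $\Theta(\lambda)=1-\lambda/3+O(\lambda^2)$. At first order the root should be cut from infinity when it lies in the hull of a single ball, and $1/3$ is indeed the mean volume of a hull of radius one. In discrete units it is $3/8$, the value $f/96$ with $f=36$ found in \cite{Gu}.

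\subsection{Scale-invariant radii and stable carpets}

Since volumes grow like the fourth power of distances, the model is scale-invariant when $\PP(\rho>j)$ decays like $j^{-4}$. For $\mu>0$ and an integer $m$, which acts as a cut-off at small scales, we take
\begin{equation}\label{eq:souplaw}
\PP(\rho>j)=\frac{\mu}{(x-1)\,x\,(x+1)(x+2)}\ ,\qquad x=j+m\ ,\quad j\ge1\ .
\end{equation}
For $\mu<49/576$, set
\[
\beta=\frac{1-\sqrt{25-24\sqrt{1+\mu}}}{2}\in\Big(0,\frac12\Big)\ ,\qquad
\alpha=\frac{8-\beta}{4+2\beta}\in\Big(\frac32,2\Big)\ .
\]

\begin{theorem}\label{thm:soup}
Fix $\mu>0$, and then $m$ large enough.
\begin{enumerate}
\item[(i)] If $\mu>49/576$, then $\theta_K=0$ for large $K$. If $\mu<49/576$, then $K^{\beta/2}\theta_K$ is bounded above and below by positive constants.
\item[(ii)] Let $\mu<49/576$. Draw a finite quadrangulation with probability proportional to $12^{-N}$, where $N$ is its number of faces, and draw the radii. Condition the vacant cluster of the root edge to have $n$ vertices. Equip it with the uniform measure on its vertices and with its own graph distance multiplied by $c\,n^{-1/(2\alpha)}$, for a suitable $c>0$. As $n\to\infty$, it converges in law to the $\alpha$-stable carpet for the Gromov--Hausdorff--Prokhorov topology.
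\end{enumerate}
\end{theorem}

\section{Derivation of the results: the strategy}\label{sec:strategy}

\subsection{Generating functions}\label{sec:gf}

In this subsection the radii may be unbounded. A \emph{configuration of perimeter $2\ell$} is a finite quadrangulation with a boundary of length $2\ell$, together with radii for which all boundary edges are vacant. The boundary need not be simple, and is rooted at a black corner. The weight of the configuration is $g^N$ times the probability of its radii, where $N$ counts inner faces and $0<g\le1/12$. Let $W_\ell$ be the total weight, with $W_0=t$, and let $W(z)=\sum_\ell W_\ell z^\ell$.

We identify rooted quadrangulations with quadrangulations of perimeter $2$ by doubling the root edge. Their generating function, including the map reduced to one edge, is
\[
Q(g)=R-gR^3\ ,\qquad\text{where }R=1+3gR^2=\frac{2}{1+\sqrt{1-12g}}\ .
\]
Its coefficients are equivalent to a multiple of $12^NN^{-5/2}$. Each $W_\ell$ is finite, since it is bounded by its value in the absence of balls.

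\medskip
\noindent\emph{First computation.} A \emph{filling} is a quadrangulation with a simple boundary and at least one inner face, rooted at a black boundary corner, with radii on its inner vertices. It must satisfy two conditions, in which distances are measured inside the filling: no ball contains a black boundary vertex, and every inner edge that touches the boundary is covered. Let $q_k$ be the total weight of the fillings of perimeter $2k$. A single face is a filling, so $q_2>0$.

\begin{lemma}\label{lem:gasket}
A configuration is equivalent to the data of the vacant cluster $\mathcal C$ of its boundary, which is an arbitrary bipartite map of perimeter $2\ell$, and of an arbitrary filling for each inner face of $\mathcal C$. Hence
\[
W_\ell=\sum_{\mathcal C}t^{\#\,\mathrm{vertices}}\prod_{\text{\rm inner faces }f}q_{\deg(f)/2}\ .
\]
\end{lemma}

\begin{proof}
Take a configuration. Each vertex of $\mathcal C$ is within distance $1$ of an uncovered black vertex, so its radius is $0$. Cutting along $\mathcal C$ gives pieces with simple boundaries, which satisfy the first condition.

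Consider any map obtained by inserting, in the faces of $\mathcal C$, pieces that satisfy the first condition. Take a path of length less than $\rho_v$ that starts from an inner vertex $v$ of a piece, and suppose that it meets the boundary of the piece. The first boundary vertex it meets is white. This vertex is the end of the path, since otherwise one more step along the boundary would put a black boundary vertex in the ball of $v$. So the balls are the same in the whole map as in the separate pieces, and all edges of $\mathcal C$ are vacant. The second condition then says exactly that $\mathcal C$ is the entire cluster.
\end{proof}

Thus $\mathcal C$ is a Boltzmann map, with face weights that we do not know. We need some classical facts on such maps. By Tutte's formula \cite{Tu}, the number of rooted bipartite maps of perimeter $2\ell$ with $n_k$ inner faces of degree $2k$ is
\begin{equation}\label{eq:tutte}
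\ell\binom{2\ell}{\ell}\frac{\big(\ell-1+\sum_k k\,n_k\big)!}{\big(\ell+1+\sum_k(k-1)n_k\big)!}\ \prod_k\frac1{n_k!}\binom{2k-1}{k}^{n_k}\ .
\end{equation}
Let $F(x)=x-\sum_k\binom{2k-1}{k}q_kx^k$, and let $Z$ be the smallest positive solution of $F(Z)=t$. Then
\begin{equation}\label{eq:disk}
W_\ell=\binom{2\ell}{\ell}\int_0^Zx^\ell F'(x)\,dx\ ,\qquad
\frac{\partial W_\ell}{\partial q_j}=\frac{\ell}{\ell+j}\binom{2\ell}{\ell}\binom{2j-1}{j}Z^{\ell+j}\ .
\end{equation}
Indeed, replace the vertex weight by $t'<t$, keeping the $q_k$ fixed. By \cite{BDG3}, $\partial W_\ell/\partial t'=\binom{2\ell}{\ell}Z(t')^\ell$, where $Z(t')$ is the smallest positive solution of $F=t'$. It is finite because $W_\ell$ is, and at most $1/(3q_2)$. Letting $t'\uparrow t$ shows that $Z$ exists, and integrating in $t'$ gives the first formula. The second follows by differentiation, as an identity between series with nonnegative coefficients.

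On $[0,Z)$ the function $F'$ is decreasing, with values in $(0,1]$. So the radius of convergence of $W$ is $z_c=1/(4Z)$. The sequence $W_\ell z_c^\ell$ is decreasing and $O(\ell^{-3/2})$, whence
\begin{equation}\label{eq:holder}
W(z_c)<\infty\ ,\qquad W(z_c)-W(z)=O(\sqrt{z_c-z})\ .
\end{equation}

\medskip
\noindent\emph{Second computation.} This one does not involve the $q_k$.

\begin{lemma}\label{lem:trees}
We have $zW=gR_0$ and $W=t+gR_0R_1$, where $(R_j)_{j\ge0}$ is the smallest nonnegative solution of
\begin{equation}\label{eq:system}
R_0=\frac{zt}{g}+zR_0R_1\ ,\qquad R_j=t_j+gR_j(R_{j-1}+R_j+R_{j+1})\quad(j\ge1)\ .
\end{equation}
\end{lemma}

\begin{proof}
Label each vertex by its distance to the set of black boundary vertices. The probability that the boundary is vacant is the product, over the vertices, of a factor $t_j$ for each vertex labelled $j$.

Add a vertex $o$ in the outer face and join it to the $\ell$ black corners. This is a bijection onto the quadrangulations rooted at an edge leaving a vertex $o$ of degree $\ell$, such that no face is incident twice to $o$. The labels are the distances to $o$ minus one.

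Apply the Cori--Vauquelin--Schaeffer bijection \cite{CS}. It gives a plane tree on the vertices other than $o$, with root label $0$ and nonnegative labels that vary by at most $1$ along edges. A face with labels $(i,i+1,i,i+1)$ gives an edge $(i+1,i+1)$, and a face $(i,i+1,i+2,i+1)$ gives an edge $(i+1,i+2)$. So edges $(0,0)$ are forbidden, edges $(0,1)$ correspond to the $\ell$ new faces and get weight $z$, and all other edges get weight $g$.

Let $R_j$, for $j\ge1$, count such trees with root label $j$. Removing the first subtree of the root gives $W=t+zWR_1$, then $R_1=t_1+R_1(zW+gR_1+gR_2)$, and the second equation of \eqref{eq:system} for $j\ge2$. Set $R_0=zW/g$. Iterating these equations from $0$ exhausts the finite trees, so the solution is the smallest one.
\end{proof}

For $z>0$, we define $R_{-1}$ by imposing the second equation of \eqref{eq:system} at $j=0$. The first equation then reads
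\begin{equation}\label{eq:z}
\frac1z=\frac{t}{gR_0}+R_1=\frac1g-R_{-1}-R_0\ .
\end{equation}
From now on $g=1/12$ unless we say otherwise. Then $(R_j)$ obeys the same recursion as $(S_j)$.

\subsection{Sending $N\to\infty$: finite and infinite clusters}\label{sec:infinite}

In this subsection $\rho\le K$. Let $I(x,y)=x+y-xy(1-gx-gy)$. Since
\[
I(x,y)-I(y,w)=(x-w)\big(1-y+gy(x+y+w)\big)\ ,
\]
the series $I(R_{j-1},R_j)$ does not depend on $j\ge K$ \cite{BDG1,BDG2}. As $j\to\infty$, $R_j$ tends to $R$ coefficientwise. So for every $g$,
\begin{equation}\label{eq:integral}
I(R_{K-1},R_K)=I(R,R)=Q(g)\ .
\end{equation}
At $g=1/12$, with $u=2-R_{K-1}$ and $v=2-R_K$, this reads $2(u-v)^2=uv(u+v)$. Apart from its cusp $u=v=0$, this cubic is parametrized by $v/u=\sigma/(\sigma+2)$, which gives
\[
(R_{K-1},R_K)=\big(U(\sigma),U(\sigma+1)\big)\ ,\qquad U(\sigma)=2-\frac4{\sigma(\sigma+1)}\ .
\]
For any $b$, the function $A(x)=2+b/(x(x+1))$ satisfies
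\begin{equation}\label{eq:exact}
A(x)\Big(1-\frac{A(x-1)+A(x)+A(x+1)}{12}\Big)=1-\frac{b(b+4)}{4(x-1)x(x+1)(x+2)}\ .
\end{equation}
Taking $b=-4$, we get $R_{K-1+i}=U(\sigma+i)$ for all $i\ge0$. These numbers are positive and finite, while $U$ is negative or infinite on $[0,1)$, so $\sigma\ge1$. To summarize, for $0\le z\le z_c$,
\begin{equation}\label{eq:s}
R_j(z)=U\big(s(z)+j\big)\quad(j\ge K-1)\ ,\qquad 2-K\le s(z)\le\infty\ .
\end{equation}
The series $R_{K-1}(z)$ is strictly increasing. Hence $s$ is finite, increasing and analytic on $[0,z_c)$, and tends to $s(z_c)$ at $z_c$. This function governs the limit of infinite maps. In the next two lemmas, primes on $W_\ell$ and $Q$ denote derivatives in $g$.

\begin{lemma}\label{lem:H}
The limits $H_\ell=\lim_{g\uparrow1/12}W_\ell''(g)/Q''(g)$ exist, and $\sum_\ell H_\ell z^\ell=\frac14\,z\,s'(z)$ for $0\le z<z_c$.
\end{lemma}

\begin{proof}
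Start from $(x,y)=(R_{K-1},R_K)$ and solve \eqref{eq:system} downwards. This expresses $R_0$, $R_1$, $W=t+gR_0R_1$ and $z=gR_0/W$ as rational functions of $(g,x,y)$. Each step $(R_j,R_{j+1})\mapsto(R_{j-1},R_j)$ has Jacobian $1$, so
\[
\frac{\partial(z,W)}{\partial(x,y)}=\frac{\partial(z,W)}{\partial(R_0,R_1)}=gz\ .
\]
At $g=1/12$ and $(x,y)=(U(\sigma),U(\sigma+1))$, a direct computation gives $\partial_yI=U'(\sigma)/3$. Since $I$ is constant along this curve, $\partial_xI=-U'(\sigma+1)/3$. Therefore
\begin{equation}\label{eq:jac}
\frac{\partial(z,I)}{\partial(x,y)}=\frac13\,\frac{dz}{d\sigma}=\frac1{3s'(z)}\ne0\qquad(0\le z<z_c)\ .
\end{equation}
Apply the implicit function theorem to \eqref{eq:integral}. Near any such $z$, and for $g\le1/12$ close to $1/12$, we get $W=w(g,Q(g),z)$ with $w$ analytic. At $g=1/12$, the derivative $\partial w/\partial Q$ is the ratio of the two Jacobians, namely $zs'(z)/4$.

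As $g\uparrow1/12$, $Q'$ stays bounded and $Q''\to\infty$. Extracting the coefficient of $z^\ell$ and differentiating twice gives the claim for small $z$. Since $H_\ell\ge0$ and $s$ is analytic on $[0,z_c)$, Pringsheim's theorem extends it to $z<z_c$.
\end{proof}

The next lemma relates $H_\ell$ to percolation. Set $B_\ell=\frac\ell2\binom{2\ell}{\ell}$ and
\[
h_\ell=\EE\Big[\frac{J+1}{J+\ell}\,;\ \text{root edge vacant}\Big]\ ,
\]
where the ratio is $1$ if $J=\infty$. As $\ell\to\infty$, $h_\ell$ decreases to $\theta$.

\begin{lemma}\label{lem:moment}
For $\ell\ge1$, we have $H_\ell=B_\ell\,Z^{\ell-1}h_\ell$.
\end{lemma}

\begin{proof}
Multiply the weight of each configuration by $N(N-1)/(g^2Q''(g))$, and call the result its \emph{mass}. The same rule, applied to all rooted quadrangulations with radii, defines a probability $\PP_g$. As $g\uparrow1/12$, $N\to\infty$ in probability, so $\PP_g$ converges locally to the UIPQ with its radii.

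For a configuration of any perimeter with $n_k$ fillings of perimeter $2k$, set
\[
e=1+\sum_kk\,n_k\ ,\quad v=2+\sum_k(k-1)n_k\ ,\quad \xi=\frac{t\,e}{v}\ ,\quad
X_\ell=t^{\ell-1}\prod_{i=0}^{\ell-2}\frac{e+i}{v+1+i}\ .
\]
For perimeter $2$, $e$ and $v$ count the edges and vertices of the cluster. Let $\mathcal A$ be any condition on the multiset of fillings. By Lemma~\ref{lem:gasket} and \eqref{eq:tutte},
\begin{equation}\label{eq:mass}
\text{mass}\{\text{perimeter }2\ell,\ \mathcal A\}=B_\ell\,\EE_g[X_\ell\,;\ \text{root edge vacant},\ \mathcal A]\ .
\end{equation}
Without a condition, the left side tends to $H_\ell$. The ratio $X_\ell/\xi^{\ell-1}$ lies between two positive constants, and tends to $1$ uniformly as $v\to\infty$. So all moments of $\xi$ stay bounded, and each $X_\ell$ is uniformly integrable.

Choose a sequence $g\uparrow1/12$ along which the law of $(v,\xi)$, on the event that the root edge is vacant, converges in $(\mathbb N\cup\{\infty\})\times[0,\infty)$. Let $\pi$ be the limiting law of $\xi$ on $\{v=\infty\}$. The radii are bounded, so the events $\{v=k\}$ are local. Therefore $\pi$ has total mass $\theta$, and
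\begin{equation}\label{eq:split}
\frac{H_\ell}{B_\ell}=\int x^{\ell-1}\pi(dx)+\EE[X_\ell\,;\ J<\infty]\ .
\end{equation}

\emph{Finite clusters.} Fix a cluster with a marked inner face of degree $2j$, and fix fillings of its other inner faces. This describes a local event. Its probability in the UIPQ is the weight of these data times $\lim_N[g^N]q_j/[g^N]Q$. So given $J=j$, the data are drawn proportionally to their weight, whose total is $\partial W_1/\partial q_j$. Comparing perimeters $2\ell$ and $2$ by \eqref{eq:tutte} again, and using \eqref{eq:disk},
\[
\EE[X_\ell\mid J=j]=\frac1{B_\ell}\,\frac{\partial W_\ell/\partial q_j}{\partial W_1/\partial q_j}=Z^{\ell-1}\,\frac{j+1}{j+\ell}\ .
\]

\emph{Infinite clusters.} It remains to show that $\pi$ is concentrated at $Z$. The series $\sum H_\ell z^\ell$ converges for $z<1/(4Z)$, so $\pi$ is carried by $[0,Z]$.

Let $x_0<x_1<Z$ and $\ell\ge3$. Take a configuration $\mathcal D$ of perimeter $2\ell-4$ and a configuration of perimeter $2$. Join the root corner of the first to the white boundary corner of the second by a new root edge. This operation is injective and produces a configuration of perimeter $2\ell$. By Lemma~\ref{lem:gasket} the weights multiply, so the resulting mass is at least the weight of $\mathcal D$ times the mass of the second configuration. If the second configuration has $\xi<x_0$ and $v$ large enough in terms of $\mathcal D$, the result has $\xi\le x_1$ and large $v$.

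Apply \eqref{eq:mass}, let $g\uparrow1/12$, and sum over larger and larger finite sets of $\mathcal D$. We obtain
\[
W_{\ell-2}\ \pi\big([0,x_0)\big)\le B_\ell\,x_1^{\ell-1}\ .
\]
The exponential growth rate of $W_\ell$ is $4Z$, and that of the right side is $4x_1$. Hence $\pi([0,x_0))=0$.
\end{proof}

Lemmas~\ref{lem:H} and~\ref{lem:moment} give the identity on which the rest of the argument is based:
\begin{equation}\label{eq:key}
s(z)=s(0)+\frac2Z\sum_{\ell\ge1}h_\ell\binom{2\ell}{\ell}\Big(\frac{z}{4z_c}\Big)^\ell\ ,\qquad\text{hence}\qquad
\theta=\frac Z2\,\lim_{z\uparrow z_c}s(z)\sqrt{1-\frac z{z_c}}\ .
\end{equation}

\section{Derivation of the results: explicit calculations}\label{sec:explicit}

\subsection{The percolation probability}\label{sec:theta}

Write $\Delta f_j=f_{j-1}-2f_j+f_{j+1}$. We shall use the following Wronskian identity several times. If $\Delta f_j=V_jf_j$ and $\Delta D_j=(V_j+\delta_j)D_j$, and if $y_j=D_j/f_j$, then
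\begin{equation}\label{eq:wronskian}
\omega_j:=D_jf_{j+1}-D_{j+1}f_j=f_jf_{j+1}(y_j-y_{j+1})\quad\text{satisfies}\quad\omega_{j-1}-\omega_j=\delta_jD_jf_j\ .
\end{equation}
In particular, let $D_j=S_j-R_j(z)$. For $j\ge0$ we have
\begin{equation}\label{eq:D}
\Delta\phi_j=V_j\phi_j\ ,\quad \Delta D_j=V_jD_j+c_jD_j^2\ ,\qquad
V_j=\frac{12t_j}{S_j^2}-3\ ,\quad c_j=\frac{12t_j}{R_jS_j^2}\ .
\end{equation}
Taking $f=\phi$, and using \eqref{eq:kappachi} and \eqref{eq:z}, we also have
\begin{equation}\label{eq:boundary}
D_{-1}+D_0=\frac1z-\kappa\ ,\qquad \omega_{-1}=\phi_0\Big(\frac1z-\kappa\Big)-\chi D_0\ .
\end{equation}

\begin{lemma}\label{lem:compare}
For any law of the radii, let $(S_j)$ and $(\phi_j)$ solve \eqref{eq:rec}, with $S_j>0$ and $\phi_j>0$ for $j\ge0$, and $\chi\ge0$. Then $R_j(z)\le S_j$ for $z\le1/\kappa$ and $j\ge0$. If $D_j/\phi_j\to0$ at $z=1/\kappa$, then $R_j(1/\kappa)=S_j$.
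\end{lemma}

\begin{proof}
The sequence $(S_j)$ is a positive solution of \eqref{eq:system} at $z=1/\kappa$, which gives the inequality. At this value of $z$, $\omega_{-1}=-\chi D_0\le0$, and $\omega_j$ is nonincreasing by \eqref{eq:wronskian}. So $D_j/\phi_j$ is nonnegative and nondecreasing. If it tends to $0$, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\rho\le K$. If $s(z_c)<\infty$, then $\theta=0$ by \eqref{eq:key}.

Suppose that $s(z_c)=\infty$. Then $R_j(z_c)=S_j>0$ for $j\ge0$, and $\kappa=1/z_c=4Z$. Let $\psi$ be the solution of $\Delta\psi_j=V_j\psi_j$ that equals $2j+1$ for $j\ge K-1$. Expand \eqref{eq:s} at large $s$ and solve the recursion downwards. We get
\begin{equation}\label{eq:expansion}
R_j(z)=S_j-\frac{4\phi_j}{s^2}+\frac{4\psi_j}{s^3}+O(s^{-4})\ ,\qquad
\frac1z-\kappa=\frac{4\chi}{s^2}-\frac{4(\psi_{-1}+\psi_0)}{s^3}+O(s^{-4})\ .
\end{equation}
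Since $z<z_c$, this gives $\chi\ge0$ and $\phi_j\ge0$ for $j\ge0$. These inequalities force $\phi_j>0$: a zero at $j\ge1$ would give two consecutive zeros, and $\phi_0=0$ would give $\chi=-\phi_1<0$. Moreover $s^2(1-z/z_c)\to4\chi/\kappa$, so \eqref{eq:key} yields
\[
\theta=\frac\kappa8\cdot2\sqrt{\chi/\kappa}=\frac14\sqrt{\chi\kappa}\ .
\]
In particular $\theta>0$ implies \eqref{eq:star}. Conversely, assume \eqref{eq:star}. By Lemma~\ref{lem:compare}, $1/\kappa\le z_c$, and $D_j\to0$ by \eqref{eq:s}. The lemma then gives $s(1/\kappa)=\infty$, and the formula for $\theta$ applies.

We turn to the faces of infinite clusters. A property that holds almost surely for the root edge of the UIPQ holds almost surely for every edge, by invariance under re-rooting. So we may assume \eqref{eq:star} and look only at the root edge. By \eqref{eq:expansion}, $W(z_c)-W(z)=O(z_c-z)$. By \eqref{eq:disk}, $W_\ell z_c^\ell\ge c\,F'(Z)\,\ell^{-3/2}$ for some $c>0$. Hence $F'(Z)=0$.

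Consider the configurations of perimeter $2$ that have a prescribed filling, of perimeter $2k$, on a given side of the root edge. Removing this filling leaves an arbitrary configuration of perimeter $2k$. By \eqref{eq:mass}, and since $\pi=\theta\,\delta_Z$, those with $v\to\infty$ have limiting mass $B_k\theta Z^{k-1}$. So the probability that the root cluster is infinite and has a finite filling on that side is
\[
\theta\sum_kq_kB_kZ^{k-1}=\theta\,\big(1-F'(Z)\big)=\theta\ .
\]

Finally let $\rho$ be unbounded. An edge is vacant if and only if it is vacant for every truncation $\min(\rho,K)$. The event that the root cluster reaches distance $L$ involves finitely many edges, so its probability is the infimum over $K$ of the same probability in the truncated models. Exchanging the infima over $K$ and $L$ gives $\theta=\inf_K\theta_K$.
\end{proof}

\subsection{Balls of fixed radius}\label{sec:fixed}

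\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Condition \eqref{eq:star} is open in $p$, and $\theta$ is nonincreasing in $p$ and in $r$. So \eqref{eq:star} holds exactly on an interval $[0,p_c)$, with $p_c\le1/9$. On this interval $S_j=R_j(z_c)\ge t$ for all $j\ge0$. (For $j=0$, use $R_0\ge12zt$ and the fact that $z_c$ is at least its value $1/8$ without balls.) By continuity, at $p_c$ we have $S_j>0$, $\phi_j\ge0$ and $\chi\ge0$. As above this forces $\phi_j>0$. Since \eqref{eq:star} fails at $p_c$, we get $\chi=0$. So $p_c$ is the first positive zero of $\chi$.

\emph{The critical point.} At $p_c$, Lemma~\ref{lem:compare} gives $s(z_c)=\infty$. The Wronskian $\psi_{j+1}\phi_j-\psi_j\phi_{j+1}$ equals $2$, and $\phi_{-1}=-\phi_0$, so $\psi_{-1}+\psi_0=-2/\phi_0\neq0$. By \eqref{eq:expansion}, $s(z)\sim c\,(z_c-z)^{-1/3}$. Here and below $c$ is a positive constant that may change from one formula to the next. The coefficients in \eqref{eq:key} are monotone, so Karamata's theorem gives $h_\ell\sim c\,\ell^{-1/6}$.

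Now $h_\ell$ is the Stieltjes transform of the measure with mass $(j+1)\PP(J=j)$ at $j$. By the Tauberian theorem for this transform \cite[Sect.~1.7]{BGT}, $\EE[J+1;\,J\le\ell]\sim c\,\ell^{5/6}$. Summation by parts gives $\PP(J>\ell)\sim c\,\ell^{-1/6}$.

\emph{Above the critical point.} Let $p>p_c$. By monotonicity we may decrease $p$ slightly, and so assume that it is not a zero of $\chi$. Since $\theta=0$, the proof of Theorem~\ref{thm:main} shows that $s_c=s(z_c)$ is finite. The map $s\mapsto(z,W)$ is an immersion at $s_c$, by the first Jacobian in Lemma~\ref{lem:H}. So if $dz/ds$ vanishes at $s_c$, then $dW/ds$ does not, and \eqref{eq:holder} shows that the zero is simple. In all cases $s'(z)=O((z_c-z)^{-1/2})$. By \eqref{eq:jac} and Cramer's rule, $\partial_gW(z)$ obeys the same bound.

On the other hand, \eqref{eq:disk} gives
\[
\partial_gW_\ell=\binom{2\ell}{\ell}Z^\ell\sum_k\frac{\ell}{\ell+k}\,a_k\ ,\qquad a_k=\binom{2k-1}{k}Z^k\,\partial_gq_k\ .
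\]
The inner sum increases with $\ell$ to $\sum_ka_k$. The bound on $\partial_gW(z)$ shows that this limit is finite.

A filling with $N$ faces has at most $2N$ inner edges. So the fillings of perimeter $2k$, with a marked inner edge in place of the boundary root, have total weight at most $2g\,\partial_gq_k/k$. Consider the vacant clusters of the UIPQ that have the root edge inside one of their finite fillings. By Fatou's lemma and Lemma~\ref{lem:moment}, their expected number is at most
\[
\sum_k\frac{2g\,\partial_gq_k}{k}\,H_k\le\frac{2g}{Z}\sum_ka_k<\infty\ .
\]
All vacant clusters are finite, so almost surely only finitely many vacant cycles surround the root edge. Now join two faces when they share a covered edge. If all the resulting components were finite, every finite connected set of faces would be surrounded by a vacant cycle, namely the outer boundary of the components that it meets. So one component is infinite.
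\end{proof}

\subsection{The Brownian plane}\label{sec:plane}

In terms of $w_j=S_j-2$, the first recursion in \eqref{eq:rec} reads
\begin{equation}\label{eq:w}
\Delta w_j=\frac{3\big(4(1-t_j)-w_j^2\big)}{2+w_j}\ .
\end{equation}
Let $r\to\infty$ with $r^4p\to8\lambda/9$, and set $\tau=(2\lambda/3)^{1/4}$. As functions of $x=1-j/r$, the sequences $r^2w_j$ and $\phi_j$ obey a finite difference scheme of step $1/r$ for the initial value problem
\[
w''=8\tau^4-\tfrac32w^2\ ,\quad\phi''=-3w\phi\ ,\qquad w(0)=w'(0)=\phi'(0)=0\ ,\quad\phi(0)=1\ .
\]
Using $\slem'^2=1-\slem^4$, one checks that $(\slem^2)''=2-6\slem^4$ and $\Phi''=-12\slem^2\Phi$. So the solution is $w=4\tau^2\slem^2(\tau x)$, $\phi=\Phi(\tau x)$. By Gronwall's lemma the scheme converges to it, uniformly for $-1\le j\le r$. In particular $\kappa=8+O(r^{-2})$ and $\chi\to2\Phi(\tau)$.

If $\tau<\tau_c$, then \eqref{eq:star} holds for large $r$ and
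\begin{equation}\label{eq:limit}
\theta\longrightarrow\Theta_*(\lambda):=\sqrt{\Phi(\tau)}\ .
\end{equation}
If $\tau>\tau_c$, then some $\phi_j$ with $j\geq0$ is negative for large $r$, because the zeros of $\Phi$ are simple. This proves that $r^4p_c(r)\to8\lambda_c/9$.

To identify $\Theta_*$ with $\Theta$, we must exclude finite clusters that are much larger than the balls.

\begin{lemma}\label{lem:tight}
Let $r^4p\to8\lambda/9$ with $\lambda<\lambda_c$. Then
\[
\lim_{L\to\infty}\limsup_{r\to\infty}\ \PP\big(J<\infty,\ \text{the root cluster reaches distance }Lr\big)=0\ .
\]
\end{lemma}

\begin{proof}
\emph{The perimeter.} Let $M$ be a large integer, and set $n=Mr^2$, $z=(1-1/n)z_c$ and $s=s(z)$. Since $h_\ell$ decreases to $\theta$ and $s(0)\ge-r$, \eqref{eq:key} gives
\begin{equation}\label{eq:tight}
\frac Z2(s+r)\ \ge\ \theta(\sqrt n-1)+c\,(h_n-\theta)\sqrt n\ ,
\end{equation}
with an absolute constant $c>0$. We claim that $Zs/(2\sqrt n)\le\theta+O(M^{-1/8})$, uniformly for large $r$. This is clear if $s\le M^{1/4}r$.

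Otherwise, set $\eta_j=D_j-4\phi_j/s^2$. By \eqref{eq:s}, $\eta_r=O(r/s^3)$ and $\eta_{r-1}-\eta_r=O(s^{-3})$. By \eqref{eq:D}, $\Delta\eta_j=V_j\eta_j+c_jD_j^2$, where $V_j=O(r^{-2})$, and $c_j$ and $\phi_j$ are bounded. Solve downwards. As long as $|\eta_j|\le s^{-2}$, the last term is $O(s^{-4})$, and Gronwall's lemma gives $\eta_j=O(r/s^3)$. For large $M$ this is smaller than $s^{-2}$, so the bound holds down to $j=-1$. By \eqref{eq:boundary},
\[
\frac{\kappa}{n-1}=\frac1z-\kappa=\frac4{s^2}\big(\chi+O(M^{-1/4})\big)\ ,
\]
which proves the claim. Inserting it in \eqref{eq:tight}, we get
\[
\PP(Mr^2\le J<\infty)\le2(h_n-\theta)=O(M^{-1/8})\ .
\]

\emph{The diameter.} Condition on $J=j\le Mr^2$ and delete the infinite filling. What remains is a finite quadrangulation of perimeter $2j$ with a marked edge, and it contains the cluster. By the proof of Lemma~\ref{lem:moment}, each such map has probability at most $12^{-N}/(\partial W_1/\partial q_j)$. The sum of $12^{-N}$ over these maps is the value of $\partial W_1/\partial q_j$ without balls, for which $Z=2$. So by \eqref{eq:disk}, our law has density at most $(2/Z)^{j+1}=(8/\kappa)^{j+1}=e^{O(M)}$ with respect to the law proportional to $12^{-N}$.

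Marking a vertex in place of an edge changes this density by a bounded factor. The pointed map is then coded by $j$ independent labelled trees, attached along a random walk bridge of length of order $j$. Distances to the marked vertex equal the labels up to a shift \cite{BDG3}. In one tree, the probability that some label differs from the root label by $x$ or more is at most $2-U(x+1)\le4/x^2$. So the diameter divided by $\sqrt j$ is tight. Let $L\to\infty$, and then $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let $\lambda<\lambda_c$, and choose each vertex as a centre with probability $8\lambda/(9r^4)$. The rescaled UIPQ and its centres converge jointly to the Brownian plane and its Poisson points. We may assume that the convergence is almost sure. Both spaces are geodesic, so a path in a bounded region of one of them is followed within distance $o(1)$ by a path in the other.

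Let $E_L$ be the event that the root of the Brownian plane is joined to distance $L$ outside the unit balls. Then $\PP(E_L)$ decreases to $\Theta(\lambda)$. Fix a small $\epsilon>0$. For large $r$, if the root edge percolates for the radius $\lceil(1+\epsilon)r\rceil$, then $E_L$ occurs. Conversely, if $E_L$ occurs, then for large $r$ the root cluster for the radius $\lfloor(1-\epsilon)r\rfloor$ reaches distance $(L-1)r$. By \eqref{eq:limit} and Lemma~\ref{lem:tight},
\[
\Theta_*\big((1+\epsilon)^4\lambda\big)\le\Theta(\lambda)\le\Theta_*\big((1-\epsilon)^4\lambda\big)\ .
\]
Letting $\epsilon\to0$ gives $\Theta=\Theta_*$ below $\lambda_c$. Since $\Theta$ is nonincreasing and $\Theta_*$ tends to $0$ at $\lambda_c$, we get $\Theta=0$ on $[\lambda_c,\infty)$.
\end{proof}

\section{Scale-invariant radii}\label{sec:soup}

We now prove Theorem~\ref{thm:soup}. Write $x=j+m$, and let $b=2\sqrt{1+\mu}-2$, so that $b(b+4)=4\mu$. By \eqref{eq:exact},
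\[
S_j=2+w_j\ ,\qquad w_j=\frac b{x(x+1)}\qquad(j\ge0)
\]
solves \eqref{eq:rec} for $j\ge1$. The equation at $j=0$ defines $S_{-1}$. We have $V_j=-3b/x^2+O(x^{-3})$, uniformly in $m$. The condition $\mu<49/576$ means that $3b<1/4$, and then $\beta(1-\beta)=3b$.

In that case $f_j=x^\beta$ satisfies $\Delta f_j=(V_j-\delta_j)f_j$ with $\delta_j=O(x^{-3})$. By \eqref{eq:wronskian}, $\phi=fy$ solves $\Delta\phi_j=V_j\phi_j$ for $j\geq1$ as soon as
\[
y_j=1+\sum_{i\ge j}\frac1{f_if_{i+1}}\sum_{k>i}\delta_kf_k^2y_k\ .
\]
The operator on the right has norm $O(1/m)$ on bounded sequences. For large $m$ we thus get a solution with
\[
\phi_j=x^\beta\big(1+O(1/x)\big)\ ,\qquad \phi_{j+1}/\phi_j=1+\beta/x+O(x^{-2})\ .
\]
It is positive and increasing, and $\chi=(2+O(1/m))\,m^\beta>0$ by \eqref{eq:kappachi}. We fix such an $m$. From now on, constants may depend on it.

\subsection{The threshold}

We mark with a superscript $K$ the quantities of Theorem~\ref{thm:main} for the radii $\min(\rho,K)$. Both $w$ and $w^K$ satisfy \eqref{eq:w} for $1\le j\le K-1$, and $w^K_{K-1}=w^K_K=0$.

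\emph{The case $\mu<49/576$.} Let $D=w-w^K$. We show by downward induction that $0\le w_j^K\le w_j$. Suppose that this holds from the index $j\ge1$ on. Since $w$ is convex, \eqref{eq:w} shows that $w^K$ is convex at these indices, so $w^K_{j-1}\ge w^K_j\ge0$. Next, $D$ satisfies an equation of the form \eqref{eq:D}. Its Wronskian with $\phi$ is positive at $K-1$, because $w$ decreases and $\phi$ increases. By \eqref{eq:wronskian} it stays positive down to $j-1$, so $D_{j-1}\ge0$. This completes the induction.

Now $\Delta D_j=\big(12t_j/(S_jS_j^K)-3\big)D_j\le0$. So $D$ is concave on $[0,K]$, and
\[
D_j\le w_K+K(w_{K-1}-w_K)=O(K^{-2})\ .
\]
Hence $0\le V_j^K-V_j\le CK^{-2}$ for $j<K$.

Apply \eqref{eq:wronskian} to $y=\phi^K/\phi$. The Wronskian at $K-1$ is $\phi_K-\phi_{K-1}$, which is positive and $O(K^{\beta-1})$. It follows that $y$ is decreasing on $[0,K]$, so $y_j\ge1/\phi_K$. Since $\sum_{i<k}1/(\phi_i\phi_{i+1})=O(k^{1-2\beta})$, it also follows that
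\[
y_j\le CK^{-\beta}+CK^{-2}\sum_{j<k<K}k\,y_k\ .
\]
Gronwall's lemma gives $y_j=O(K^{-\beta})$. Finally \eqref{eq:kappachi} gives $\chi\,y_0\le\chi^K\le3\phi_0y_0$, and $\kappa^K$ is of order $1$. So \eqref{eq:star} holds, and $\theta_K$ is of order $K^{-\beta/2}$.

\emph{The case $\mu>49/576$.} By monotonicity we may assume that $\mu<1$. Let $G_j(w_j)$ denote the right side of \eqref{eq:w}. Then
\[
w_j^K=\sum_{j<i<K}(i-j)\,G_i(w_i^K)\ ,\qquad w_j=\sum_{i>j}(i-j)\,G_i(w_i)\ .
\]
Let $\bar w_j=\mu/(x(x+1))=\sum_{i>j}6(i-j)(1-t_i)$. On $[0,\bar w_j]$ we have
\[
0\le G_j\le6(1-t_j)\ ,\qquad |G_j'|\le3\bar w_j+3(1-t_j)\le3x(x+1)(1-t_j)\ .
\]
The first bound gives $0\le w^K\le\bar w$ by downward induction. So every pointwise limit point of $w^K$ solves the same summed equation as $w$. The second bound shows that this equation is a contraction of ratio $\mu/2$ for the norm $\sup_jx(x+1)|w_j|$. Hence $w^K\to w$ and $V^K\to V$ pointwise.

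Suppose that $\theta_K>0$ for all $K$, so that $\phi^K>0$. Let $f$ be finitely supported in $\{1,2,\dots\}$. Summation by parts gives
\[
\sum_j\big[(f_{j+1}-f_j)^2+V_j^Kf_j^2\big]=\sum_j\phi_j^K\phi_{j+1}^K\Big(\frac{f_{j+1}}{\phi^K_{j+1}}-\frac{f_j}{\phi^K_j}\Big)^2\ge0\ .
\]
Let $K\to\infty$. Then take $f_j=f(j/L)$, with $f$ smooth and compactly supported in $(0,\infty)$, and let $L\to\infty$. We get $\int f'^2\ge3b\int f^2/x^2$. Since $3b>1/4$, this contradicts the optimality of the constant in Hardy's inequality. This proves (i).

\subsection{The carpets}

Let $\mu<49/576$. We determine the singularity of $W$ at $z_*=1/\kappa$. Since $\phi_j\to\infty$, Lemma~\ref{lem:compare} gives $R_j(z_*)=S_j$. For $z_*/2\le z<z_*$, set $D_j=S_j-R_j(z)>0$ and $y_j=D_j/\phi_j$ for $j\ge0$.

We first note that $D_j=O(j^{-2})$, uniformly in $z$. To see this, keep in $R_j$ only the trees whose labels all exceed $j/2$, and lower all their vertex weights to $t'=t_{\lceil j/2\rceil}$. Without the constraint on the labels, the total weight would be $2-2\sqrt{1-t'}=2-O(j^{-2})$. The trees that violate the constraint have weight at most $2-U(j/2)=O(j^{-2})$.

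It follows that $c_j\to3/2$ uniformly in $z$, and that $\omega_j\to0$ as $j\to\infty$. So \eqref{eq:wronskian} and \eqref{eq:D} give
\begin{equation}\label{eq:sum}
\omega_j=\sum_{i>j}c_i\,\phi_i^3\,y_i^2\quad(j\ge-1)\ ,\qquad y_j-y_{j+1}=\frac{\omega_j}{\phi_j\phi_{j+1}}\quad(j\ge0)\ .
\end{equation}
Define $L$ by $y_0=L^{-2-\beta}$, so that $L\to\infty$ as $z\uparrow z_*$. The function $Y_L(u)=y_{\lfloor uL\rfloor}/y_0$ is nonincreasing and bounded by $\min(1,Cu^{-2-\beta})$. By Helly's theorem it has limit points. By \eqref{eq:sum} and dominated convergence, which applies because $2\beta<1$, each limit point satisfies
\[
Y(u)=1-\frac32\int_0^u a^{-2\beta}\int_a^\infty v^{3\beta}\,Y(v)^2\,dv\,da\ .
\]
Thus $(u^{2\beta}Y')'=\frac32u^{3\beta}Y^2$, with $Y\ge0$, $Y(0)=1$ and $Y(\infty)=0$. The difference of two such functions cannot have a positive maximum, so $Y$ is unique. Using \eqref{eq:sum} again,
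\[
\omega_{-1}\sim L^{\beta-3}\cdot\frac32\int_0^\infty v^{3\beta}Y(v)^2\,dv=c\,y_0^{\gamma}\ ,\qquad\gamma=\frac{3-\beta}{2+\beta}=\alpha-\frac12\in\Big(1,\frac32\Big)\ .
\]

Let $\delta=1/z-\kappa$. Since $\gamma>1$, \eqref{eq:boundary} gives first $\delta\sim\chi y_0$, and then
\[
12\,zW(z)=S_0-D_0=S_0-\frac{\phi_0}{\chi}\,\delta+\big(c+o(1)\big)\,\delta^\gamma\ .
\]
In particular $z_c=z_*$. By the Tauberian theorem \cite[Theorem~8.1.6]{BGT}, $\sum_{k\ge\ell}W_kz_c^k\sim c\,\ell^{-\gamma}$. The terms decrease, so $W_\ell z_c^\ell\sim c\,\ell^{-\gamma-1}$. By \eqref{eq:disk}, this means that $\int_0^Z(x/Z)^\ell F'(x)\,dx\sim c\,\ell^{-\alpha}$. Karamata's theorem now gives
\begin{equation}\label{eq:nongeneric}
t-F(x)\sim c\,(Z-x)^\alpha\qquad\text{as }x\uparrow Z\ .
\end{equation}

By Lemma~\ref{lem:gasket} and Euler's formula, the cluster in (ii) is a Boltzmann map with face weights $\hat q_k=t^{k-1}q_k$, conditioned to have $n$ vertices. Let $\hat g(x)=1+\sum_k\binom{2k-1}{k}\hat q_kx^k$. Theorem~1.1 of \cite{CMR} states that such maps, with distances multiplied by a constant times $n^{-1/(2\alpha)}$, converge to the $\alpha$-stable carpet, provided that $\hat g$ has a smallest positive fixed point $\hat z$ and $\hat g(x)-x\sim c\,(\hat z-x)^\alpha$ as $x\uparrow\hat z$. Since $\hat g(x)-x=(t-F(tx))/t$, this condition is \eqref{eq:nongeneric}. This proves (ii).\qed

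\section{Conclusion}\label{sec:conclusion}

The solution rests on two properties of the model. A vacant cycle screens the balls on one side from the other side, so vacant clusters are Boltzmann maps. The probability that a boundary is vacant depends only on the distances to that boundary, so it can be computed with labelled trees. The vacant set percolates when the solution of the tree recursion reaches the cusp of the cubic \eqref{eq:integral} with $\chi>0$.

Several questions are left open. On the Brownian plane we have treated only the vacant set; Theorems~\ref{thm:main} and~\ref{thm:fixed} suggest that $\lambda_c$ is also the threshold for the union of the balls. We have not treated the value $\mu=49/576$, where we expect the carpet of index $3/2$ with logarithmic corrections. We expect that, for the other families of maps considered in \cite{Gu}, the rescaled thresholds converge to the same constant $\lambda_c$. Finally, Theorem~\ref{thm:soup} concerns the intrinsic distance of the clusters. It suggests that the stable carpets can be realized as subsets of the Brownian sphere, of dimension $4-\beta/2$ for the Brownian distance.

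\begin{thebibliography}{99}

\bibitem{ATT} D. Ahlberg, V. Tassion and A. Teixeira, \emph{Sharpness of the phase transition for continuum percolation in $\mathbb R^2$}, Probab. Theory Related Fields 172 (2018).

\bibitem{An} O. Angel, \emph{Growth and percolation on the uniform infinite planar triangulation}, Geom. Funct. Anal. 13 (2003).

\bibitem{AC} O. Angel and N. Curien, \emph{Percolations on random maps I: half-plane models}, Ann. Inst. H. Poincar\'e Probab. Statist. 51 (2015).

\bibitem{BCM} O. Bernardi, N. Curien and G. Miermont, \emph{A Boltzmann approach to percolation on random triangulations}, Canad. J. Math. 71 (2019).

\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.

\bibitem{BBG} G. Borot, J. Bouttier and E. Guitter, \emph{A recursive approach to the $O(n)$ model on random maps via nested loops}, J. Phys. A 45 (2012).

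\bibitem{BDG1} J. Bouttier, P. Di Francesco and E. Guitter, \emph{Geodesic distance in planar graphs}, Nuclear Phys. B 663 (2003).

\bibitem{BDG2} J. Bouttier, P. Di Francesco and E. Guitter, \emph{Statistics of planar graphs viewed from a vertex: a study via labeled trees}, Nuclear Phys. B 675 (2003).

\bibitem{BDG3} J. Bouttier, P. Di Francesco and E. Guitter, \emph{Planar maps as labeled mobiles}, Electron. J. Combin. 11 (2004).

\bibitem{CS} P. Chassaing and G. Schaeffer, \emph{Random planar lattices and integrated superBrownian excursion}, Probab. Theory Related Fields 128 (2004).

\bibitem{CLG1} N. Curien and J.-F. Le Gall, \emph{The Brownian plane}, J. Theoret. Probab. 27 (2014).

\bibitem{CLG2} N. Curien and J.-F. Le Gall, \emph{The hull process of the Brownian plane}, Probab. Theory Related Fields 166 (2016).

\bibitem{CMR} N. Curien, G. Miermont and A. Riera, \emph{The scaling limit of planar maps with large faces}, arXiv:2501.18566.

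\bibitem{Gi} E. N. Gilbert, \emph{Random plane networks}, J. Soc. Indust. Appl. Math. 9 (1961).

\bibitem{Gu} E. Guitter, \emph{Refined universal laws for hull volumes and perimeters in large planar maps}, arXiv:1611.02871.

\bibitem{Kr} M. Krikun, \emph{Local structure of random quadrangulations}, arXiv:math/0512304.

\bibitem{LGM} J.-F. Le Gall and G. Miermont, \emph{Scaling limits of random planar maps with large faces}, Ann. Probab. 39 (2011).

\bibitem{Me} L. M\'enard, \emph{Percolation probability and critical exponents for site percolation on the UIPT}, Canad. J. Math. 75 (2023).

\bibitem{MN} L. M\'enard and P. Nolin, \emph{Percolation on uniform infinite planar maps}, Electron. J. Probab. 19 (2014).

\bibitem{NW} \c{S}. Nacu and W. Werner, \emph{Random soups, carpets and fractal dimensions}, J. London Math. Soc. 83 (2011).

\bibitem{SW} S. Sheffield and W. Werner, \emph{Conformal loop ensembles: the Markovian characterization and the loop-soup construction}, Ann. of Math. 176 (2012).

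\bibitem{Tu} W. T. Tutte, \emph{A census of slicings}, Canad. J. Math. 14 (1962).

\bibitem{We} Y. Wen, \emph{The Brownian plane with minimal neck baby universe}, Random Structures Algorithms 51 (2017).

\end{thebibliography}

\end{document}
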